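\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}

\def\A{\mathbf{A}}
\def\G{\mathbf{G}}
\def\I{\mathbf{I}}
\def\x{\mathbf{x}}
\def\y{\mathbf{y}}
\def\z{\mathbf{z}}
\def\h{\mathbf{h}}
\def\w{\mathbf{w}}
\def\e{\mathbf{e}}
\def\one{\mathbf{1}}
\def\PPhi{\boldsymbol{\Phi}}
\def\PPsi{\boldsymbol{\Psi}}
\def\RR{\mathbb{R}}
\def\Prob{\mathbb{P}}
\def\E{\mathbb{E}}

\begin{document}

\title{Multiscale Modulated Frames for Compressed Sensing:\\ Basis Pursuit Without the Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Basis pursuit needs about $2s\log(n/s)$ Gaussian measurements to recover a typical $s$-sparse signal of length $n\gg s$, and structured sensing matrices are usually designed to approach this number. We show that the logarithm can be removed by changing the matrix alone. For every $s$ and $n$, there is a matrix with $O(s)$ rows for which ordinary basis pursuit recovers all signals on all but a fraction $1/(2s)$ of the supports. It can be constructed deterministically in polynomial time, or chosen to admit near-linear-time multiplication. Hence the Donoho--Tanner transition is suboptimal for basis pursuit by an unbounded factor. More generally, we determine, up to absolute constants, the least number of measurements that basis pursuit needs over all matrices, as a function of the length, the sparsity, the failure probability and the stability constant. As an application, for $2\le k\le cd$, the largest fraction of $k$-sets of vertices that form faces of a $d$-dimensional centrally symmetric polytope with many vertices is $1-k^{-\Theta(d/k)}$.
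\end{abstract}

\section{Introduction}
In compressed sensing (CS), a vector $\x\in\RR^n$ with at most $s$ significant entries is observed through $\y=\A\x+\w$, where $\A\in\RR^{m\times n}$ and $\|\w\|_2\le\epsilon$. The standard decoder is basis pursuit (BP),
\begin{align}\label{eqn: bp}
\hat\x\in\arg\min\{\|\z\|_1:\ \|\A\z-\y\|_2\le\epsilon\}.
\end{align}
For Gaussian $\A$ and $\epsilon=0$, a given sparse signal is recovered when $m$ exceeds the Donoho--Tanner threshold, which is asymptotic to $2s\log(n/s)$ as $s/n\to0$ \cite{DT09}. The same threshold is observed for many structured and deterministic matrices \cite{DTobs,MJGD}. Since $2s$ measurements already determine an $s$-sparse signal, the factor $\log(n/s)$ is often regarded as the cost of convex relaxation.

The Gaussian count has therefore become the target for structured designs. Zhang, Gan, Sun and Ling \cite{ZGSL} asked how far the gap to it can be reduced. They showed that randomly modulated unit-norm tight frames (UTFs) have the restricted isometry property (RIP) with $O(s\log^2s\log^2n)$ rows. For the RIP, the order $s\log(n/s)$ cannot be beaten. A practical system, however, has to recover the signal in front of it with high probability, and this is also what phase transition experiments measure. Three questions arise for this task.
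\begin{enumerate}
\item Is $s\log(n/s)$ a limit of BP, or only of the matrices that have been tried?
\item How many measurements does BP need with the best matrix, for a prescribed failure probability and stability?
\item Can the best order be reached by explicit or fast matrices?
\end{enumerate}

We answer all three up to absolute constants. With suitable deterministic modulations, $O(s)$ measurements suffice, however large $n$ is. The decoder is \eqref{eqn: bp}, without weights or side information, and nothing is assumed about the signs or magnitudes of the entries. A new converse, valid for every matrix, shows that the construction has the optimal order at every failure probability.

\subsection{Organization of the Paper}
Section \ref{sec: review} reviews earlier bounds and the ideas that we borrow. Section \ref{sec: main} describes the framework and states the main theorems. Section \ref{sec: design} gives explicit and fast sensing models and the application to polytopes. Section \ref{sec: conclusion} concludes, and the Appendices contain the proofs.

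\subsection{Notations and Preliminaries}
Let $[n]=\{0,\dots,n-1\}$. The standard basis vectors are $\e_j$, and $\x_S$ is the restriction of $\x$ to $S$. For a vector $\z$ divided into blocks $\z_c$, we put $\|\z\|_{2,1}=\sum_c\|\z_c\|_2$. Logarithms are natural unless a base is shown. The letters $c,C$ in bounds denote positive absolute constants. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ when $a\lesssim b\lesssim a$.

\subsubsection{Recoverable supports}
\begin{dfn}
A set $S\subset[n]$ is \emph{$K$-recoverable} by $\A$ if, for every $\x\in\RR^n$, every solution of \eqref{eqn: bp} with $\y=\A\x$ and $\epsilon=0$ obeys
\begin{align}\label{eqn: stable}
\|\hat\x-\x\|_1\le K\|\x_{S^c}\|_1 .
\end{align}
It is \emph{$\infty$-recoverable} if every $\x$ supported on $S$ is the unique solution. We denote by $m^*(n,s,p,K)$ the least number of rows of a matrix by which all but a fraction $p$ of the $s$-subsets of $[n]$ are $K$-recoverable.
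\end{dfn}
After a uniformly random permutation of its columns, such a matrix handles \emph{each fixed} support with probability at least $1-p$. Conversely, averaging turns a random matrix with this property into a deterministic matrix as in the definition. The case $p=0$ is uniform recovery.

\subsubsection{Null space property}
We use the following standard criterion \cite[Ch.~4]{FR}.
\begin{lemma}\label{lem: nsp}
Let $0<\gamma\le1$, and suppose that for all $\h\in\RR^n$,
\begin{align}\label{eqn: nsp}
\|\h_S\|_1\le(1-\gamma)\|\h_{S^c}\|_1+\tau\|\A\h\|_2 .
\end{align}
Then every solution of \eqref{eqn: bp} satisfies $\|\hat\x-\x\|_1\le\frac{4-2\gamma}{\gamma}\|\x_{S^c}\|_1+\frac{4\tau}{\gamma}\epsilon$. For $\epsilon=0$, it suffices that \eqref{eqn: nsp} holds on $\ker\A$.
\end{lemma}

\section{Review of existing bounds}\label{sec: review}
\subsection{Random and structured matrices}
The analysis in \cite{ZGSL} rests on the chaos bound of Krahmer, Mendelson and Rauhut \cite{KMR}. For subsampled Fourier matrices, Burstein, Iosevich and Krause \cite{BIK} recently proved the RIP with $O(s\log(2s)\log(2en/s))$ rows, while $O(s\log n)$ rows recover a fixed signal \cite{CRT}. For a random support and a fixed ratio $m/n$, Chen et al.\ \cite{CZJDL} show that subsampled bounded unitary matrices allow $s\asymp m/\log(en/m)$. The Gaussian threshold itself extends to large classes of matrices with independent entries \cite{BLM,OT}. None of these results goes below the Gaussian order.

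\subsection{Lower bounds}
Order $s\log(n/s)$ is necessary if BP must recover \emph{every} $s$-sparse signal, $s\ge2$ \cite{LN,FPRU}. It is also necessary, for any decoder, if the stability constant must be bounded \cite{DIPW}. For a large approximation factor $K$, the relevant quantity is $s\log(n/s)/\log K$, which purpose-built decoders nearly attain \cite{PW}. These bounds leave open exact recovery of a typical signal by BP.

\subsection{Recovery from a linear number of measurements}
Prony's method uses $2s$ measurements. Spatially coupled message passing reaches the information-theoretic limit for a known prior \cite{KMSSZ,DJM}. Both replace the decoder. For \emph{nonnegative} signals, linear programming succeeds with $2s+1$ measurements, because cyclic polytopes are neighborly \cite{DT05}.

For signed signals, BP is governed by the centrally symmetric polytope spanned by the columns of $\pm\A$ \cite{Don}. The closest work to ours is that of Barvinok and Novik \cite{BN} and of Barvinok, Lee and Novik \cite{BLN}. They obtain such polytopes with arbitrarily many vertices, for which most small vertex sets are faces, by placing clusters of points on symmetric moment curves. The dimension that they need is superlinear in $s$. We know of no earlier matrix with $O(s)$ rows for which BP recovers typical signed signals for unrestricted $n$.

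We take the idea of clustered columns from \cite{BN,BLN}. Quadratic peaks around the spikes, and the associated weighted error, are familiar from super-resolution \cite{CFG}. Geometrically decreasing measurement budgets are common in sketching \cite{GLPS}. The new step is to resolve collisions at all scales within one $\ell_1$ problem, without destroying the peaks at the coarser scales.

\section{Main results}\label{sec: main}
\subsection{Multiscale modulated frames}
Fix $2\le s\le n$ and an integer $D\ge50$. Put $Q=2^D$ and $N_\ell=sQ^\ell$. Let $H\ge1$ be the least integer with $N_H\ge n$, so that
\begin{align}\label{eqn: H}
H\le1+D^{-1}\log_2(n/s).
\end{align}
Each $j\in[n]$ has a unique expansion
\begin{align*}
j=b_0(j)+s\sum_{r=1}^{H}b_r(j)Q^{r-1},\qquad b_0(j)\in[s],\quad b_r(j)\in[Q].
\end{align*}
A \emph{cell of level $\ell$} is a residue class modulo $N_\ell$ in $[n]$. Its elements share the digits $b_0,\dots,b_\ell$.

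Choose points $\zeta_0,\dots,\zeta_{Q-1}$ in the unit ball of $\RR^D$ at mutual distances greater than $1/2$. They exist by a volume comparison and may be taken rational. For $1\le\ell\le H$, define
\begin{align*}
t_\ell(j)=\sum_{r=\ell+1}^{H}10^{\ell-r}\zeta_{b_r(j)}\in\RR^D,\qquad
\phi_\ell(j)=\big(1,\ t_\ell(j),\ \|t_\ell(j)\|_2^2\big)\in\RR^{D+2}.
\end{align*}
Let $\PPhi_\ell\x$ be the vector with one block for each of the $N_\ell$ cells of level $\ell$, given by
\begin{align*}
(\PPhi_\ell\x)_c=\sum_{j\in c}x_j\,\phi_\ell(j).
\end{align*}
In the language of \cite{ZGSL}, $\PPhi_\ell$ is a bank of $D+2$ modulated UTFs. The zero-padded signal is multiplied by a deterministic waveform and then folded by the UTF $[\I\ \I\ \cdots\ \I]$. Our sensing matrix compresses the first $L\le H$ banks with \emph{inner matrices} $\G_\ell$:
\begin{align}\label{eqn: model}
\A=\begin{bmatrix}2^{-1}\G_1\PPhi_1\\ \vdots\\ 2^{-L}\G_L\PPhi_L\end{bmatrix}.
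\end{align}

The idea is as follows. Level one has only $Qs$ cells, so its occupied cells can be handled with $O(sD)$ rows. Within a cell, a quadratic function of $t_1$ can peak at any prescribed index, however many indices the cell contains. Spikes that share a cell are passed to finer levels. A finer level perturbs the coarse peaks, and the curvature of this perturbation grows by a factor $100$ per level. The number of spikes that need the level, however, falls by a factor $2^{D}$ per level. For large $D$, the cost of making all perturbations harmless is a convergent geometric series.

\subsection{Main theorems}
\begin{theorem}\label{thm: main}
Let $2\le s\le n$ and $m\ge Cs$. There is a matrix of the form \eqref{eqn: model}, with at most $m$ rows and columns of norm at most one, with the following property. For all but a fraction $(2s)^{-cm/s}$ of the $s$-subsets $S\subset[n]$, for all $\x\in\RR^n$ and all $\|\w\|_2\le\epsilon$, every solution of \eqref{eqn: bp} satisfies
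\begin{align}\label{eqn: main}
\|\hat\x-\x\|_1\le C\Big(\frac ns\Big)^{Cs/m}\big(\|\x_{S^c}\|_1+\sqrt s\,\epsilon\big).
\end{align}
In particular, without noise, BP recovers exactly every signal supported on such a set.
\end{theorem}

The second theorem gives the whole trade-off.

\begin{theorem}\label{thm: sharp}
Let $2\le s\le n$, $0\le p\le1/2$ and $3\le K\le\infty$. Put
\begin{align*}
u=\log(1/p),\qquad \Lambda=\min\{u,\ \log(en/s)\}.
\end{align*}
Then, with the convention $1/\infty=0$,
\begin{align}\label{eqn: sharp}
m^*(n,s,p,K)\ \asymp\ s+\frac{s\Lambda}{\log(2+s\Lambda/u)}+\frac{s\log(en/s)}{\log K}.
\end{align}
The first two terms remain necessary if BP only has to recover all but a fraction $p$ of the vectors in $\{0,\pm1\}^n$ with $s$ nonzero entries. The third remains necessary if BP is replaced by an arbitrary decoder in \eqref{eqn: stable}.
\end{theorem}

\begin{proof}
Theorem \ref{thm: main} and the upper bound in \eqref{eqn: sharp} are proved in Appendix \ref{app: upper}. The lower bounds are proved in Appendix \ref{app: lower}.
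\end{proof}

The factor $(n/s)^{Cs/m}$ in \eqref{eqn: main} is thus optimal among all matrices and all decoders, up to the value of $C$. The noiseless guarantees also cover complex signals: apply \eqref{eqn: nsp} to $\mathrm{Re}(e^{i\theta}\h)$ and average over $\theta$, as in \cite[Ch.~4]{FR}.

\subsection{Comparison with the Gaussian bounds}
Table \ref{table} lists special cases of \eqref{eqn: sharp}. In each of them, a Gaussian matrix needs order $s\log(en/s)$ rows for large $s$.

\begin{table}[h]
\centering
\caption{Measurements needed by basis pursuit with the best matrix}\label{table}
\begin{tabular}{|c|c|c|c|}
\hline
Failure probability $p$ & Stability $K$ & Order of $m^*$ & Ref\\
\hline\hline
$0$ & any & $s\log(en/s)$ & \cite{LN,FPRU}\\
\hline
$1/2$ & constant & $s\log(en/s)$ & \cite{DIPW}\\
\hline
$1/(2s)$ & $\infty$ & $s$ & this paper\\
\hline
$1/(2s)$ & $K$ & $s+s\log(en/s)/\log K$ & this paper\\
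\hline
$s/n\le p\le1/2$ & $\infty$ & $s+s\log(1/p)/\log s$ & this paper\\
\hline
$e^{-s^2/n}$, with $s^2\ge n$ & $\infty$ & $s$ & this paper\\
\hline
\end{tabular}
\end{table}

For the last row, $u=s^2/n\ge1$ gives $s\Lambda/u\ge n/s$, so the second term in \eqref{eqn: sharp} is $O(s)$. In the coordinates of the phase diagram, this reads as follows.

\begin{cor}
There is an absolute constant $\rho_0>0$ with the following property. For every $\delta\in(0,1)$ and $0<\rho<\rho_0$, there are matrices with $m/n\to\delta$ for which BP recovers all signals on all but an exponentially small fraction of the supports of size $\lfloor\rho m\rfloor$.
\end{cor}

The Donoho--Tanner curve satisfies $\rho_W(\delta)\sim1/(2\log(1/\delta))$ as $\delta\to0$ \cite{DT09}. It is therefore beaten by an unbounded factor.

The matrix must be adapted to the sparsifying basis. Indeed, if $\PPsi$ is a uniformly random orthogonal matrix, then $\ker(\A\PPsi)$ is distributed as the kernel of a Gaussian matrix of the same rank, whatever $\A$ is. A scheme that works in every orthobasis cannot beat the Gaussian threshold. The logarithm is thus the cost of uniformity, of bounded stability, or of independence from the basis. The $\ell_1$ relaxation alone does not require it.

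\section{Design of new sensing models}\label{sec: design}
The proof uses only a null space inequality for each $\G_\ell$.\subsection{Explicit matrices}
The best explicit RIP matrices that we know of in the literature reach sparsity $m^{2/3-o(1)}$ \cite{KM}. Coherence-based guarantees for random supports require $m\gtrsim s\log n$ \cite{Tropp}. In \eqref{eqn: model}, the inner matrices may be polynomially far from optimal, so known expanders suffice.

\begin{theorem}\label{thm: explicit}
A deterministic algorithm, given $2\le s\le n$, outputs in time polynomial in $n$ a rational matrix with at most $Cs$ rows and $n$ columns by which all but a fraction $1/(2s)$ of the $s$-subsets are $400(n/s)^{1/25}$-recoverable.
\end{theorem}

\subsection{Fast matrices}
At fine levels there is room for the logarithmic losses in \cite{ZGSL}, so randomly modulated UTFs can serve as inner matrices.

\begin{theorem}\label{thm: fast}
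For $2\le s\le n$, there is a matrix $\A$ with at most $Cs$ rows and the recovery guarantee of Theorem \ref{thm: explicit} such that $\A$ and $\A^T$ can be applied in $O(n\log n+s\log^Cn)$ arithmetic operations.
\end{theorem}

\subsection{Centrally symmetric polytopes with many faces}
Let $f(d,N,k)$ be the largest number of $(k-1)$-dimensional faces of a centrally symmetric $d$-polytope with $N$ vertices, and put
\begin{align*}
g(d,N,k)=1-f(d,N,k)\Big/\binom Nk .
\end{align*}
Without central symmetry, cyclic polytopes make this defect zero for $k\le d/2$. With it, the bounds of \cite{BN,BLN} are
\begin{align*}
2^{-d}-o(1)\le g(d,N,k)\le k^2\,2^{-3d/(20k^22^k)}
\end{align*}
for fixed $k$ and large $d$ and $N$. We obtain the correct exponent up to constants.

\begin{theorem}\label{thm: poly}
If $2\le k\le cd$ and $N$ is even and sufficiently large in terms of $d$, then
\begin{align*}
k^{-Cd/k}\le g(d,N,k)\le k^{-cd/k}.
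\end{align*}
\end{theorem}

In particular, almost all $k$-sets of vertices can be faces for $k$ proportional to $d$, no matter how many vertices there are. The three theorems of this section are proved in Appendix \ref{app: design}.

\section{Conclusion}\label{sec: conclusion}
We have determined the order of the number of measurements that BP needs. For typical signals it is linear in the sparsity and independent of the signal length. Our constants are very large, so the gain over Gaussian matrices is asymptotic, and we claim no improvement at practical sizes. It remains open to find the best constant in $m=Cs$, and the range of $\delta$ in which the Donoho--Tanner curve can be exceeded.

\appendices
\section{Proof of the Upper Bounds}\label{app: upper}
\subsection{Inner matrices}
We first record a standard consequence of the RIP for block-sparse vectors.

\begin{lemma}\label{lem: inner}
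Consider vectors with $N$ blocks of length $b$, and let $r\ge1$ be an integer. There is a matrix $\G$ with at most $Cr(b+\log(1+N/r))$ rows such that
\begin{align}\label{eqn: rip}
\tfrac12\|\z\|_2^2\le\|\G\z\|_2^2\le\tfrac32\|\z\|_2^2
\end{align}
whenever $\z$ has at most $r$ nonzero blocks. Any matrix with this property satisfies, for all $\z$ and all sets $T$ of at most $r$ blocks,
\begin{align}\label{eqn: block nsp}
\|\z_T\|_{2,1}\le\sqrt{3|T|/r}\,\|\z\|_{2,1}+\sqrt{2|T|}\,\|\G\z\|_2 .
\end{align}
\end{lemma}
\begin{proof}
If $r\ge N$, take the identity. Otherwise use a normalized Gaussian matrix with $m'$ rows. It violates \eqref{eqn: rip} on a fixed subspace of dimension $rb$ with probability at most $2e^{Crb-cm'}$ \cite{BDDW}, and there are $\binom Nr$ subspaces to consider.

For \eqref{eqn: block nsp}, sort the blocks by decreasing norm into groups $T_0,T_1,\dots$ of size $r$. Then $\sum_{i\ge1}\|\z_{T_i}\|_2\le\|\z\|_{2,1}/\sqrt r$. Hence
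\begin{align*}
\|\z_{T_0}\|_2\le\sqrt2\,\|\G\z_{T_0}\|_2\le\sqrt2\,\|\G\z\|_2+\sqrt{3/r}\,\|\z\|_{2,1}.
\end{align*}
Finally, $\|\z_T\|_{2,1}\le\sqrt{|T|}\,\|\z_{T_0}\|_2$.
\end{proof}

Take $b=1$, $N=n$ and $r=108s$. Then \eqref{eqn: nsp} holds on the kernel with $\gamma=4/5$ for every $s$-subset, which gives the classical bound
\begin{align}\label{eqn: classical}
m^*(n,s,0,3)\lesssim s\log(en/s).
\end{align}

\subsection{A multiscale null space inequality}
Let $S\subset[n]$ with $|S|\le s$. For $i\in S$, let $\ell_i\ge1$ be the first level at which the cell of $i$ contains no other element of $S$, and call this cell $c_i$. Cells of level $H$ have at most one element, so $\ell_i\le H$. Any two cells are nested or disjoint, so the cells $c_i$ are pairwise disjoint.

Given integers $k_1,\dots,k_L$, we call $S$ \emph{admissible} if every $\ell_i$ is at most $L$, and at most $k_\ell$ elements have $\ell_i=\ell$.

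\begin{prop}\label{prop: key}
Suppose that for every $\ell\le L$, every $\z$ and every set $T$ of at most $k_\ell$ blocks,
\begin{align}\label{eqn: inner}
\|\z_T\|_{2,1}\le10^{-3\ell}\|\z\|_{2,1}+\sqrt{2|T|}\,\|\G_\ell\z\|_2 .
\end{align}
Then the matrix \eqref{eqn: model} satisfies \eqref{eqn: nsp} for every admissible $S$, with $\gamma=100^{-H}$ and $\tau=4\cdot2^H\sqrt s$. If \eqref{eqn: inner} is assumed only on $\ker\G_\ell$, the conclusion holds on $\ker\A$.
\end{prop}
\begin{proof}
We have $\|t_\ell(j)\|_2\le1/9$ and $\|\phi_\ell(j)\|_2\le\sqrt2$. If the digits of $i$ and $j$ first differ at position $r>\ell$, then
\begin{align}\label{eqn: sep}
\|t_\ell(j)-t_\ell(i)\|_2\ge10^{\ell-r}\big(\tfrac12-\tfrac29\big)\ge\tfrac14\,10^{\ell-r}.
\end{align}
For $i\in S$ and $j\in c_i$, put $v_j=t_{\ell_i}(j)-t_{\ell_i}(i)$ and $\omega_j=\|v_j\|_2^2$. Put $\omega_j=1$ if $j$ lies in none of the $c_i$. Then $\omega_j=0$ on $S$, and \eqref{eqn: sep} gives
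\begin{align}\label{eqn: omega}
100^{1-H}/16\le\omega_j\le1\qquad(j\notin S).
\end{align}
Fix $\h\in\RR^n$ and define
\begin{align*}
\Delta=\sum_j\omega_j|h_j|,\qquad Y_i=\|(\PPhi_{\ell_i}\h)_{c_i}\|_2,\qquad Y=\sum_{i\in S}Y_i .
\end{align*}

\emph{Step 1: peaks.} For $j\in c_i$, we have $1-\omega_j=\langle q_i,\phi_{\ell_i}(j)\rangle$, where
\begin{align*}
q_i=\big(1-\|t_{\ell_i}(i)\|_2^2,\ 2t_{\ell_i}(i),\ -1\big),\qquad\|q_i\|_2\le2.
\end{align*}
Therefore $h_i=\langle q_i,(\PPhi_{\ell_i}\h)_{c_i}\rangle-\sum_{j\in c_i\setminus\{i\}}(1-\omega_j)h_j$. Taking absolute values and summing over the disjoint cells, we obtain
\begin{align}\label{eqn: step1}
\|\h_S\|_1\le2Y+\sum_{j\notin S}(1-\omega_j)|h_j|=\|\h_{S^c}\|_1-\Delta+2Y .
\end{align}

\emph{Step 2: comparison of scales.} We claim that for every $\ell\le L$,
\begin{align}\label{eqn: step2}
\|\PPhi_\ell\h\|_{2,1}\le100^\ell(\Delta+Y).
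\end{align}
Fix $i\in S$ and let $\rho=10^{\ell-\ell_i}\le10^{\ell-1}$. For $v\in\RR^D$, let $J_iv$ be the block vector that equals $\rho\,(0,\,v,\,2\langle t_\ell(i),v\rangle)$ at the level-$\ell$ cell of $i$ and vanishes elsewhere. The map $J_i$ is linear, and $\|J_iv\|_{2,1}\le2\rho\|v\|_2$. For $j\in c_i$, consider the remainder
\begin{align*}
R_j=\PPhi_\ell\e_j-\PPhi_\ell\e_i-J_iv_j .
\end{align*}
Suppose first that $j$ and $i$ lie in the same cell of level $\ell$. They then share their digits up to position $\max\{\ell,\ell_i\}$, so $t_\ell(j)-t_\ell(i)=\rho v_j$. Expanding the square in $\phi_\ell$ gives $\|R_j\|_{2,1}=\rho^2\omega_j$.

Otherwise their digits first differ at a position $r$ with $\ell_i<r\le\ell$. Then $4\rho\|v_j\|_2\ge1$ by \eqref{eqn: sep}, and
\begin{align*}
\|R_j\|_{2,1}\le2\sqrt2+2\rho\|v_j\|_2\le56\rho^2\omega_j .
\end{align*}
In both cases $\|R_j\|_{2,1}\le100^\ell\omega_j$. Now write
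\begin{align*}
\sum_{j\in c_i}h_j\PPhi_\ell\e_j=\Big(\sum_{j\in c_i}h_j\Big)\PPhi_\ell\e_i+J_i\Big(\sum_{j\in c_i}h_jv_j\Big)+\sum_{j\in c_i}h_jR_j .
\end{align*}
By the definition of $Y_i$, the two sums in parentheses have norms at most $Y_i$ and $2Y_i$. So the first two terms together have norm at most $(\sqrt2+4\rho)Y_i\le100^\ell Y_i$. An index $j$ outside all the $c_i$ contributes at most $\sqrt2|h_j|=\sqrt2\,\omega_j|h_j|$ to $\|\PPhi_\ell\h\|_{2,1}$. Summing all contributions proves \eqref{eqn: step2}.

\emph{Step 3: absorption.} Apply \eqref{eqn: inner} to $\z=\PPhi_\ell\h$ and $T_\ell=\{c_i:\ell_i=\ell\}$, and sum over $\ell$. By \eqref{eqn: step2} and the Cauchy--Schwarz inequality,
\begin{align*}
Y\le\sum_{\ell=1}^L10^{-\ell}(\Delta+Y)+\sum_{\ell=1}^L\sqrt{2|T_\ell|}\,\|\G_\ell\PPhi_\ell\h\|_2
\le\frac{\Delta+Y}{9}+2^H\sqrt{2s}\,\|\A\h\|_2 .
\end{align*}
Thus $2Y\le\Delta/4+\tau\|\A\h\|_2$. Substitute this into \eqref{eqn: step1}, and note that $\frac34\Delta\ge100^{-H}\|\h_{S^c}\|_1$ by \eqref{eqn: omega}. This proves \eqref{eqn: nsp}. If $\A\h=0$, then \eqref{eqn: inner} was applied only to vectors in $\ker\G_\ell$.
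\end{proof}

By Lemma \ref{lem: nsp} and \eqref{eqn: H}, every admissible set is then $K_D$-recoverable, where
\begin{align}\label{eqn: KD}
K_D=400\,(n/s)^{7/D}.
\end{align}

\subsection{Most supports are admissible}
For a finite parameter $u\ge\log(2s)$, set
\begin{align}\label{eqn: params}
L=\min\{H,\lceil4u/D\rceil\},\qquad k_1=s,\qquad k_\ell=\lceil2w_\ell\rceil,\qquad
w_\ell=6sQ^{-(\ell-1)/2}+\frac{9u}{D(\ell-1)}\quad(2\le\ell\le L).
\end{align}
Since $D(L-1)<4u$, we have $w_\ell\ge2$ and $k_\ell\le3w_\ell$.

\begin{lemma}\label{lem: prob}
A uniformly random $s$-subset of $[n]$ is admissible with probability at least $1-e^{-u}$.
\end{lemma}
\begin{proof}
Draw the elements one at a time. For $1\le\ell<H$, let $W_\ell$ count the draws that land in an already occupied cell of level $\ell$. Here $n>N_\ell\ge2s$, and an occupied cell has at most $\lceil n/N_\ell\rceil-1\le n/N_\ell$ unused elements. Given the earlier draws, each draw is therefore counted with probability at most $2s/N_\ell=2Q^{-\ell}$. So $W_\ell$ is stochastically dominated by a binomial variable of mean $2sQ^{-\ell}$.

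At most $2W_\ell$ elements have $\ell_i>\ell$. For $2\le\ell\le L$, the Chernoff bound gives
\begin{align*}
\Prob(W_{\ell-1}\ge w_\ell)\le\Big(\frac{2esQ^{-(\ell-1)}}{w_\ell}\Big)^{w_\ell}\le Q^{-(\ell-1)w_\ell/2}\le e^{-3u}.
\end{align*}
These probabilities sum to at most $ue^{-3u}\le e^{-u}/2$. If $L<H$, we also need $W_L=0$. In that case $DL\ge4u$, and
$\Prob(W_L>0)\le2sQ^{-L}\le e^u2^{-4u}\le e^{-u}/2$, because $u\ge\log4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main} and of the upper bound in Theorem \ref{thm: sharp}}
\begin{proof}
Use the parameters \eqref{eqn: params}. Take $\G_\ell$ from Lemma \ref{lem: inner} with $N=N_\ell$, $b=D+2$ and $r=3\cdot10^{6\ell}k_\ell$. Then \eqref{eqn: inner} holds, and each column of $\A$ has squared norm at most $\sum_{\ell\ge1}3\cdot4^{-\ell}=1$.

Level one uses $O(sD)$ rows. For $\ell\ge2$, we have $N_\ell/k_\ell\le Q^{2\ell}$, so the number of rows of $\G_\ell$ is at most
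\begin{align*}
C\,10^{6\ell}k_\ell D\ell\lesssim10^{6\ell}\big(sD\ell Q^{-(\ell-1)/2}+u\big).
\end{align*}
Since $Q^{1/2}>10^7$, the first terms sum to $O(sD)$. The second terms sum to $O(u10^{6L})$. By \eqref{eqn: H} and \eqref{eqn: params}, $L\le1+4\Lambda/D$, where $\Lambda=\min\{u,\log(en/s)\}$. Hence
\begin{align}\label{eqn: rows}
\text{number of rows of }\A\ \lesssim\ sD+u\,e^{56\Lambda/D}.
\end{align}

For Theorem \ref{thm: main}, let $D\ge120$ and $u=(D/120)\log(2s)$. The last term in \eqref{eqn: rows} is at most $D\log(2s)\,(2s)^{1/2}\le2sD$. We may therefore take $D=\lfloor cm/s\rfloor$. The fraction of inadmissible sets is at most $(2s)^{-D/120}$. Proposition \ref{prop: key} and Lemma \ref{lem: nsp} give \eqref{eqn: main}, since $200^H\le200(n/s)^{8/D}$.

For Theorem \ref{thm: sharp}, write $R=s\Lambda/u$. At $u=\log(2s)$ we have $1\le\Lambda\le\log(2s)$ and $R\ge s/\log(2s)$, so the second term of \eqref{eqn: sharp} is $O(s)$. By monotonicity of $m^*$ in $p$, we may thus assume $u\ge\log(2s)$.

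If $R<1$, then $\Lambda=\log(en/s)$. In this case, and also if $K<400^2$, the right side of \eqref{eqn: sharp} is of order $s\log(en/s)$, and \eqref{eqn: classical} applies. In the remaining case, choose
\begin{align*}
D=\Big\lceil50+\frac{112\Lambda}{\log(2+R)}+\frac{14\log(n/s)}{\log K}\Big\rceil .
\end{align*}
Then $K_D\le400\sqrt K\le K$. Moreover, since $R\ge1$,
\begin{align*}
u\,e^{56\Lambda/D}\le\frac{s\Lambda\sqrt{2+R}}{R}\lesssim\frac{s\Lambda}{\log(2+R)} .
\end{align*}
So \eqref{eqn: rows} is the required bound.
\end{proof}

\section{Proof of the Lower Bounds}\label{app: lower}
Let $\A\in\RR^{m\times n}$ be arbitrary, and give its range the norm $\|\y\|_{\A}=\min\{\|\z\|_1:\A\z=\y\}$. By volume comparison, a ball of radius $a$ in this norm contains at most $(1+2a/r)^m$ points at mutual distances greater than $r$. It can therefore be covered by that many balls of radius $r$.

If a vector with support $S$ is the unique BP solution, then $\A$ is injective on $\RR^S$, because the $\ell_1$ norm is affine on $\RR^S$ near that vector. This gives $m\ge s$.

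\subsection{The cost of reliability}
Call $\x\in\{0,\pm1\}^n$ \emph{bad} if $\|\A\x\|_{\A}<\|\x\|_1$, and call $\|\x\|_1$ its weight. BP does not recover a bad vector. By the triangle inequality, a bad vector stays bad when nonzero entries are added. So the fraction of bad vectors is nondecreasing in the weight.

\begin{prop}\label{prop: lower}
Let $2\le s\le n$, and suppose that at most a fraction $p\le1/2$ of the vectors of weight $s$ are bad. With $u$ and $\Lambda$ as in Theorem \ref{thm: sharp},
\begin{align*}
m\ge\frac{\lfloor s/2\rfloor\,(\Lambda-4)}{12\log(2+s\Lambda/u)} .
\end{align*}
\end{prop}
\begin{proof}
We use the standard consequence of data processing that, for probability measures $\nu,\mu$ and any event $E$,
\begin{align}\label{eqn: kl}
\nu(E)\log\frac1{\mu(E)}\le D_{\mathrm{KL}}(\nu\|\mu)+\log2 .
\end{align}
Put $k=\lfloor s/2\rfloor$, $b=\lfloor n/k\rfloor$ and $q=\min\{k,\lfloor u/\Lambda\rfloor\}\ge1$.

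Choose disjoint $b$-subsets $B_1,\dots,B_k$ of $[n]$ uniformly at random. Given these sets, let $X_1,\dots,X_k$ be independent, with $X_i$ uniform on $\{\pm\e_j:j\in B_i\}$, and put $X=\sum_iX_i$. Let $X'=\sum_iX_i'$ be a second vector with the same law. Let $J$ be an independent uniform $q$-subset of $\{1,\dots,k\}$, and define
\begin{align*}
J'=\{i\in J:\ X_i'\ne\pm X_i\},\qquad V=X-\sum_{i\in J'}X_i' .
\end{align*}
The weight of $V$ is $k+|J'|\le s$. When $X'$ is drawn independently of $X$, the law of $V$ is invariant under signed permutations, so $V$ is bad with probability at most $p$. Fix $B_1,\dots,B_k$ for which this bound still holds, and denote this independent coupling by $\mu$.

We now define a second coupling $\nu$. Partition the ball of radius $k$ into at most $(1+6k/q)^m$ pieces of diameter at most $2q/3$, and let $Z$ be the piece containing $\A X$. Its entropy is at most $k\beta$, where
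\begin{align*}
\beta=\frac mk\log(1+6k/q).
\end{align*}
Under $\nu$, the vectors $X$ and $X'$ are conditionally independent and identically distributed given $Z$. Then $\|\A(X-X')\|_{\A}<q$. Since $V=(X-X')+\sum_{i\notin J'}X_i'$, we get
\begin{align*}
\|\A V\|_{\A}<q+k-|J'| .
\end{align*}
Thus, under $\nu$, the vector $V$ is bad whenever $|J'|\ge q/2$.

All mutual informations below refer to $\nu$. Let $\pi=k^{-1}\sum_i\nu(X_i'=\pm X_i)$. Data processing and the independence of the $X_i'$ give
\begin{align*}
\frac1k\sum_iI(X_i;X_i')\le\frac1k\sum_iI(Z;X_i')\le\frac1kI(Z;X')\le\beta .
\end{align*}
Under $\mu$, the event $X_i'=\pm X_i$ has probability $1/b$. Applying \eqref{eqn: kl} to $(i,X_i,X_i')$ with $i$ uniform, we find $\pi\log b\le\beta+\log2$.

If $\pi\le1/4$, Markov's inequality gives $\nu(|J'|\ge q/2)\ge1/2$, so $\nu(V\text{ is bad})\ge1/2$. The divergence between the laws of $(J,X,(X_i')_{i\in J})$ under $\nu$ and $\mu$ is
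\begin{align*}
\E_J\,I\big(X;(X_i')_{i\in J}\big)\le\E_J\,I\big(Z;(X_i')_{i\in J}\big)\le\frac qk\,I(Z;X')\le q\beta .
\end{align*}
The middle step combines the independence of the $X_i'$ with Shearer's inequality for their entropies given $Z$. Now \eqref{eqn: kl} yields $u/2\le q\beta+\log2$.

Whether or not $\pi\le1/4$, we conclude that
\begin{align*}
\beta\ge\min\Big\{\frac{\log b}4,\ \frac u{2q}\Big\}-\log2\ge\frac\Lambda4-1,
\end{align*}
because $b\ge n/s$ and $u/q\ge\Lambda$. Finally, $k/q\le\max\{1,s\Lambda/u\}$, so $\log(1+6k/q)\le3\log(2+s\Lambda/u)$. The proposition follows.
\end{proof}

Together with $m\ge s$, this proves that the second term of \eqref{eqn: sharp} is necessary.

\subsection{The cost of stability}
We adapt the volume argument of \cite{DIPW} to a majority of the supports. Suppose that some decoder satisfies \eqref{eqn: stable}, with $K<\infty$, for at least half of the $s$-subsets. Then $m\ge s$, by injectivity on such a subset.

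A random $s$-subset meets a fixed one in at least $s/2$ elements with probability at most $2^s(s/n)^{s/2}$. Greedy selection therefore gives at least $\frac12(n/(4s))^{s/2}$ good sets with pairwise $\|\one_S-\one_{S'}\|_1>s$.

If $\A\one_{S'}=\A(\one_S+\z)$, the decoder must output $\one_{S'}$ on these data. So \eqref{eqn: stable} for $S$ gives $\|\one_S+\z-\one_{S'}\|_1\le K\|\z\|_1$, and hence $\|\z\|_1>s/(K+1)$. The points $\A\one_S$ lie in the ball of radius $s$, so
\begin{align*}
(2K+3)^m\ge\tfrac12\big(n/(4s)\big)^{s/2}.
\end{align*}
Combined with $m\ge s$ and $K\ge3$, this gives $m\log K\gtrsim s\log(en/s)$. Theorem \ref{thm: sharp} is proved.\hfill$\square$

\section{Proofs for Section \ref{sec: design}}\label{app: design}
For Theorems \ref{thm: explicit} and \ref{thm: fast}, take $u=\log(2s)$ in \eqref{eqn: params}, and let $D\ge180$ be an absolute constant. Then $K_D\le400(n/s)^{1/25}$. For $\ell\le L$, we have $Q^{(\ell-1)/6}\le2^{2u/3}\le\sqrt{2s}$. Since also $u\le\sqrt{2s}$,
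\begin{align}\label{eqn: k decay}
k_\ell\le20\,s\,Q^{-(\ell-1)/6}.
\end{align}

Call $\G$ a \emph{$(k,\eta)$-matrix} if $\|\z_T\|_1\le\eta\|\z\|_1$ for all $\z\in\ker\G$ and $|T|\le k$. Put $\eta_\ell=10^{-3\ell}/\sqrt{D+2}$. Applying a $(k_\ell,\eta_\ell)$-matrix separately to each of the $D+2$ components gives \eqref{eqn: inner} on the kernel. By Proposition \ref{prop: key} and Lemma \ref{lem: prob}, it remains to find such matrices with $N_\ell$ columns and $O(s)$ rows in total.

A bipartite graph of left degree $d$ is a $(k,\theta)$-expander if each set $T$ of at most $k$ left vertices has at least $(1-\theta)d|T|$ neighbors. We use three known facts, in which $N$ is the number of left vertices.
\begin{itemize}
\item[(E1)] For $\theta\le1/4$, the adjacency matrix of a $(2k,\theta)$-expander is a $(k,4\theta)$-matrix \cite{BGIKS}.
\item[(E2)] For $k\le N/2$, there are $(k,\theta)$-expanders with $d\lesssim\theta^{-1}\log(N/k)$ and $O(\theta^{-2}k\log(N/k))$ right vertices \cite{BGIKS}.
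\item[(E3)] For each fixed $\alpha>0$, there are explicit $(k,\theta)$-expanders with $d=O((\log N\log k/\theta)^{1+1/\alpha})$ and at most $d^2k^{1+\alpha}$ right vertices \cite{GUV}.
\end{itemize}

\subsection{Proof of Theorem \ref{thm: explicit}}
The losses in (E3) depend on $N$ and $k$, whereas we need them to depend only on $N/k$. We arrange this by a Tanner-type construction, in the spirit of \cite{GLR}.

\begin{lemma}\label{lem: tanner}
There is an absolute constant $a$ such that, for $1\le k\le N$ and $0<\eta<1$, a $(k,\eta)$-matrix with entries in $\{0,1\}$, $N$ columns and at most $a\eta^{-a}k^{9/10}N^{1/10}$ rows can be constructed in time polynomial in $N/\eta$.
\end{lemma}
\begin{proof}
Let $\kappa=k/N$ and $\lambda=\kappa^{1/20}$. Powers of the Margulis graphs \cite[Sec.~8]{HLW} provide, for every perfect square $v$, an explicit $d$-regular multigraph on $v$ vertices whose transition matrix $P$ has norm at most $\lambda$ on mean-zero vectors. We can choose $d$ independent of $v$, with $1/\kappa\le d\le(2/\kappa)^C$. Put $b=d^{19}$.

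Use (E1) and (E3) with a sufficiently small absolute $\alpha$, or the identity matrix when $2k'>b'$. For $k'\le b'\le b$, they give an explicit $(k',\eta/20)$-matrix with $b'$ columns and at most
\begin{align}\label{eqn: local}
C\eta^{-C}\kappa^{-1/20}k'
\end{align}
rows. This settles the case $N\le b$.

Otherwise choose $v$ with $N\le vb\le4N$. Index the columns by the $vb$ walks with $20$ vertices; surplus columns are deleted at the end. For each of the $20$ positions and each vertex, form a \emph{group} consisting of the $b$ walks that visit this vertex at this position. On every group, impose the matrix from \eqref{eqn: local} with $k'=\min\{b,\lceil\sigma b\rceil\}$, where $\sigma=2^{20}\kappa/\lambda$. Since $\sigma b\ge1$, the number of rows is at most $C\eta^{-C}\kappa^{-1/20}\sigma N\lesssim\eta^{-C}k\kappa^{-1/10}$.

We claim that every nonempty set $T$ of at most $k$ walks meets some group in at least one and at most $\sigma b$ elements. Suppose not, and let $U_i$ be the set of vertices visited by $T$ at position $i$. Then $|U_i|\le|T|/(\sigma b)\le\lambda v$. Each submatrix $P_{U_i,U_{i+1}}$ thus has norm at most $2\lambda$. Counting the walks through $U_1,\dots,U_{20}$ gives
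\begin{align*}
|T|\le b\sqrt{|U_1||U_{20}|}\,(2\lambda)^{19}\le|T|(2\lambda)^{19}/\sigma=|T|/2,
\end{align*}
a contradiction.

Remove from $T$ all its elements in such a group, and repeat. This partitions $T$ into sets of size at most $k'$ lying in distinct groups. Each walk belongs to $20$ groups, so the local inequalities add up to $\|\z_T\|_1\le\eta\|\z\|_1$ on the kernel.
\end{proof}

By Lemma \ref{lem: tanner} and \eqref{eqn: k decay}, level $\ell$ needs at most $C_D\,s\,(10^{3a}Q^{-1/20})^\ell$ rows, where $C_D$ depends only on $D$. Fix $D$ so large that $10^{3a}Q^{-1/20}\le1/2$. The total is then $O(s)$. Since $H=O(\log n)$, all dimensions and all $1/\eta_\ell$ are polynomial in $n$, and the entries are rationals with $O(\log n)$ bits.\hfill$\square$

\subsection{Proof of Theorem \ref{thm: fast}}
Take $D=180$, so that $k_\ell\lesssim s10^{-9\ell}$. Each $\PPhi_\ell$ has $O(n)$ nonzero entries, and there are $O(\log n)$ levels.

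For the levels with $10^\ell<\log^2n$, use (E1) and (E2). The number of rows is $O(10^{6\ell}k_\ell\log(N_\ell/k_\ell))=O(s\ell10^{-3\ell})$. Here $N_\ell\le s\log^Cn$, and the degree is polylogarithmic in $n$.

For the other levels, let $N'$ be the least power of two with $N'\ge N_\ell$. Use a matrix $\mathbf{U}\mathbf{D}\mathbf{B}$, where $\mathbf{B}$ is the normalized Hadamard matrix of size $N'$, $\mathbf{D}$ is a diagonal matrix of random signs, and $\mathbf{U}$ consists of rescaled rows of $\mathbf{B}$. By \cite[Theorem~III.2]{ZGSL}, some realization with $O(r\log^4N')$ rows satisfies \eqref{eqn: rip} for $r$-sparse vectors. If this number exceeds $N'$, use the identity instead. Take $r=\lceil3k_\ell/\eta_\ell^2\rceil\lesssim s10^{-3\ell}$. By \eqref{eqn: block nsp}, we obtain a $(k_\ell,\eta_\ell)$-matrix with $O(s10^{-3\ell}\log^4n)=O(s10^{-\ell})$ rows. It and its transpose can be applied in $O(N_\ell\log n)$ operations.

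Summing over the levels, and using $\sum_\ell N_\ell\lesssim n$, proves the theorem.\hfill$\square$

\subsection{Proof of Theorem \ref{thm: poly}}
Write $N=2n$. The number of $k$-sets of vertices without an antipodal pair is $2^k\binom nk=(1-o(1))\binom Nk$.

For the upper bound on $g$, take the matrix of Theorem \ref{thm: main} with $s=k$ and $m=d$. Discard dependent rows and append new ones to obtain a $d\times n$ matrix of rank $d$. This does not enlarge the kernel. If a sign vector of weight $k$ is the unique BP solution, then the corresponding signed columns span a $(k-1)$-face of the convex hull of the columns of $\pm\A$ \cite{Don}. Singletons are admissible, so all $2n$ signed columns are distinct vertices. Hence $g\le(2k)^{-cd/k}+o(1)$.

For the lower bound, let the vertices of the polytope be the columns of $\pm\A$. Every $(k-1)$-face is determined by $k$ affinely independent vertices in it. These contain no antipodal pair, and their sum has norm $k$, so they define a sign vector that is not bad. Now take $p=k^{-Cd/k}$ and $n$ so large that $\Lambda=u$. If at most a fraction $p$ of the sign vectors of weight $k$ were bad, Proposition \ref{prop: lower} would give
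\begin{align*}
d\ge\frac{\lfloor k/2\rfloor\,\big(C(d/k)\log k-4\big)}{12\log(2+k)},
\end{align*}
which is false for a large absolute $C$. Hence $g\ge k^{-Cd/k}$.\hfill$\square$

\end{document}
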